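\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corr}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\resit}{r\acute{e}sit}
\newcommand{\id}{\mathrm{id}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}

\title[Random generation of the Nottingham group]{Limit vector fields and random generation of the Nottingham group}
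\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the closed subgroups of the Nottingham group over a finite field.
First, we attach vector fields to such a subgroup by rescaling its elements near the identity.
We use them to show that every closed subgroup that is not open preserves a subfield, or a differential structure from a short list.
We deduce that, over every finite field, two random elements generate an open subgroup with probability one.
In odd characteristic one of the two can be any prescribed nontrivial element, and we bound the Hausdorff dimension of the set of its exceptional partners.
\end{abstract}

\maketitle

\section{Introduction}

Let~$\K$ be a finite field of characteristic~$p$.
The \emph{Nottingham group}~$\cN$ is the set~$t + t^2 \K[[t]]$ under composition, and its elements are the \emph{wildly ramified} power series.
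It is a finitely generated pro-$p$ group, and it contains a copy of every countably based pro-$p$ group~\cite{Cam97}.
See, \emph{e.g.}, \cite{Cam00,Sha00} for background, and \cite{BK03,BS97,Ers04,Fes99} for results on its closed subgroups.

In spite of this wealth of subgroups, it has long been expected that two Haar random elements of~$\cN$ topologically generate an open subgroup.
This conjecture is attributed to Shalev; see~\cite{Sha00,Sze05} for the surrounding questions.
We prove it for every finite field (Theorem~\ref{t:random} in~\S\ref{s:intro random}).
The main step is a criterion for a closed subgroup to be open (Theorem~\ref{t:criterion} in~\S\ref{s:intro criterion}, and Proposition~\ref{p:two} for~$p = 2$).
For odd~$p$ we also bound the size of the exceptional set (Theorem~\ref{t:dimension} in~\S\ref{s:intro dimension}).

Our starting point is the work of Nordqvist and Rivera-Letelier~\cite{NRL20} on the iterates of a single series~$f$ in~$\cN$, and on its lower ramification numbers
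\[ i_n(f) \coloneqq \ord(f^{p^n}(t) - t) - 1. \]
Suppose that~$p$ is odd, that~$1 \le q \le p - 1$, that $f \equiv t(1 + t^q + bt^{2q}) \bmod t^{3q + 2}$, and that the iterative residue $\resit(f) = \frac{q + 1}{2} - b$ is nonzero.
Using the difference operator~$u \mapsto u \circ f - u$, they show in~\cite[\S4.1]{NRL20} that for every~$n \ge 1$ the series~$f^{p^n}(t) - t$ is a nonzero constant times
\[ t^{i_n(f) + 1} \left( 1 - \resit(f) t^q + \cdots \right). \]
So, although the iterates tend to the identity, their rescaled displacements retain an invariant of~$f$.
We apply this idea to all the elements of a subgroup at once.
The limits of the rescaled displacements are vector fields, and they form a Lie algebra on which the subgroup acts.
Either this Lie algebra is large and the subgroup is open, or it yields an invariant structure.
The difference operator and the lower ramification numbers then show that a given series preserves few structures.

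The precise statements follow.

\subsection{Random generation}
\label{s:intro random}
For~$f$ and~$g$ in~$\cN$, denote by~$\langle f, g \rangle$ the closed subgroup they generate.
We endow~$\cN$ with its Haar probability measure.

\begin{thm}[Random generation]
\label{t:random}
Let~$\K$ be a finite field, and~$f$ an element of~$\cN$ of infinite order.
Then~$\langle f, g \rangle$ is open for almost every~$g$ in~$\cN$.
Moreover, $\langle f, g \rangle$ is open for almost every pair~$(f, g)$ in~$\cN \times \cN$.
\end{thm}

To our knowledge, the closest earlier results are the following.
Szegedy showed that random elements of the Nottingham group generate an abstract free group~\cite{Sze05}.
For~$\K = \F_p$ with~$p \ge 5$, the group~$\cN$ has polynomial subgroup growth by a result of Leedham-Green and Shalev, see~\cite{LS03}.
A Borel--Cantelli argument as in Mann's paper~\cite{Man96} then shows that a sufficiently large number of random elements generate an open subgroup.
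For semisimple groups over local fields, random generation was studied by Barnea and Larsen~\cite{BL04}, using Pink's description of compact subgroups~\cite{Pin98}.

\subsection{Closed subgroups that are not open}
\label{s:intro criterion}
Our next result plays for~$\cN$ the r\^ole of Pink's theorem.
Put~$X \coloneqq \K((t))$, and let~$X^p = \K((t^p))$ be its subfield of $p$-th powers.
We write~$u(h)$ for~$u \circ h$, and~$u^{[j]}$ for the $j$-th Hasse derivative of~$u$.
We identify~$w$ in~$X$ with the vector field~$w \frac{d}{dt}$, and for~$h$ in~$\cN$ put
\[ h^* w \coloneqq \frac{w(h)}{h'}
\quad \text{and} \quad
S(h) \coloneqq \frac{h^{[3]}}{h'} - \left( \frac{h^{[2]}}{h'} \right)^2. \]
In characteristic zero~$6S$ is the Schwarzian derivative, so in every characteristic
\begin{equation}
\label{e:schwarz}
S(g \circ h) = S(g)(h) \, (h')^2 + S(h).
\end{equation}

\begin{thm}[Openness criterion]
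\label{t:criterion}
Let~$\K$ be a finite field of odd characteristic.
A closed subgroup~$H$ of~$\cN$ fails to be open if and only if it preserves one of the following.
\begin{enumerate}
\item[(a)] A \emph{subfield}: a closed subfield~$Y \neq X$, with~$X/Y$ finite and separable, such that~$Y \circ h = Y$ for every~$h$ in~$H$.
\item[(b)] A \emph{line}: a subspace~$X^p v$, with~$v \neq 0$, such that~$h^* v \in X^p v$ for every~$h$ in~$H$.
\item[(c)] A \emph{projective connection}: an element~$\rho$ of~$X$ such that $\rho(h) (h')^2 + S(h) = \rho$ for every~$h$ in~$H$.
\end{enumerate}
\end{thm}

\begin{corr}
For odd~$p$, every subgroup of~$\cN$ that is maximal among closed subgroups of infinite index is the stabilizer of a subfield, of a line, or of a projective connection.
\end{corr}

Barnea and Shalev restricted the graded Lie algebras of closed subgroups, and hence their Hausdorff dimensions~\cite{BS97}.
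Large subgroups of types~(a) and~(b) occur among the index subgroups of Barnea and Klopsch~\cite{BK03}, and large subgroups of type~(c) were constructed by Ershov~\cite{Ers04}.
Theorem~\ref{t:criterion} says that there is no other type of obstruction.

Its proof borrows three further ideas.
Vector fields obtained as limits of rescaled elements are a standard tool for groups of holomorphic germs, see~\cite{Nak94}.
The subfield in~(a) is an analogue of the trace field in~\cite{Pin98}.
We construct it from an identity for vector fields on the line that goes back to Razmyslov, see~\cite{Raz94}.

\subsection{Size of the exceptional set}
\label{s:intro dimension}
We use the distance~$|\K|^{- \ord(g - h)}$, for which~$\cN$ has Hausdorff dimension~$1$ and sets of smaller dimension have measure zero.
Put~$\delta_3 \coloneqq 2/3$, $\delta_5 \coloneqq 3/5$, and~$\delta_p \coloneqq 1/2$ for~$p \ge 7$.

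\begin{thm}[Dimension of the exceptional set]
\label{t:dimension}
Let~$\K$ be a finite field of odd characteristic~$p$, and let~$f \neq \id$ be in~$\cN$.
Then the set of those~$g$ in~$\cN$ for which~$\langle f, g \rangle$ is not open has Hausdorff dimension at most~$8/9$.
If~$f$ has infinite order, then this dimension is at most~$\delta_p$.
\end{thm}

The bound~$\delta_p$ is attained for every odd~$p$, see Example~\ref{ex:sharp} in~\S\ref{s:examples}.

\subsection{Organization}
In~\S\ref{s:limit} we construct the limit vector fields.
In~\S\ref{s:odd} we prove the ``only if'' part of Theorem~\ref{t:criterion}, and in~\S\ref{s:two} its analogue for~$p = 2$.
In~\S\ref{s:counting} we count the structures preserved by a series and the series preserving a structure, and complete the proofs of the three theorems.
Examples and a question are in~\S\ref{s:examples}.

\section{Limit vector fields}
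\label{s:limit}
In this section~$p$ is arbitrary.
We denote by~$O(t^n)$ an element of~$X$ of order at least~$n$, and put~$[u, w] \coloneqq u w' - u' w$.
By the \emph{commutator} of~$x$ and~$y$ in~$\cN$ we mean~$(x \circ y) \circ (y \circ x)^{-1}$.
If a sequence of integers~$(a_n)$ converges in~$\Z_p$, then for each~$h$ in~$\cN$ the limit
\begin{equation}
\label{e:chi}
\chi(h) \coloneqq \lim_{n \to + \infty} (h/t)^{a_n}
\end{equation}
exists.
It is a $p^j$-th power if every~$a_n$ is divisible by~$p^j$.

\begin{prop}
\label{p:limit}
Let~$H$ be an infinite closed subgroup of~$\cN$.
There is a sequence~$(a_n)$ of multiples of~$p^2$, tending to~$+\infty$ and convergent in~$\Z_p$, such that the sets
\[ \fh_d \coloneqq \left\{ w \in X : t^{- d a_n} (x_n - t) \to w \text{ for some sequence~$(x_n)$ in~$H$} \right\}, \quad d \ge 1, \]
have the following properties.
\begin{enumerate}
\item Each~$\fh_d$ is an additive group, and~$\fh_1 \neq 0$.
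\item For all~$d$ and~$e$ we have~$[\fh_d, \fh_e] \subset \fh_{d + e}$.
\item For each~$h$ in~$H$, the map~$w \mapsto \chi(h)^d h^* w$ is a bijection of~$\fh_d$.
\end{enumerate}
\end{prop}

We first record the expansions on which the proof rests.

\begin{lemma}
\label{l:taylor}
Let~$x = t + u$, $y = t + w$ and~$h$ be in~$\cN$, and let~$z$ be the commutator of~$x$ and~$y$.
With~$m \coloneqq \ord u$ and~$m' \coloneqq \ord w$, we have
\begin{align*}
x \circ y & = t + u + w + O(t^{m + m' - 1}), \\
z & = t - [u, w] + O(t^{m + m' + \min\{m, m'\} - 2}), \\
h^{-1} \circ x \circ h & = t + h^* u + O(t^{2m}).
\end{align*}
\end{lemma}

\begin{proof}
Taylor's formula gives $x \circ y = t + w + u + u' w + O(t^{m + 2m' - 2})$.
This implies the first formula, and also the second, because $(z - t) \circ (y \circ x) = x \circ y - y \circ x$.
The third is Taylor's formula for~$h^{-1}(h + u(h))$.
\end{proof}

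\begin{proof}[Proof of Proposition~\ref{p:limit}]
Choose a sequence~$(x_n)$ in~$H \setminus \{ \id \}$ converging to~$\id$.
If~$H$ contains a series~$f$ of infinite order, we can take~$x_n = f^{p^n}$.
Let~$a_n$ be the largest multiple of~$p^2$ not exceeding~$\ord(x_n - t)$.
Since~$\K$ is finite, along a subsequence~$(a_n)$ converges in~$\Z_p$ and~$t^{- a_n}(x_n - t)$ has a nonzero limit.
Thus~$\fh_1 \neq 0$.
The remaining assertions follow from the three formulas of Lemma~\ref{l:taylor}, in the same order.
For~(2) we use that~$t^{a_n}$ has zero derivative.
In~(3), the inverse map is the one associated with~$h^{-1}$.
\end{proof}

The following lemma is used to recognize subfields as in Theorem~\ref{t:criterion}(a).

\begin{lemma}
\label{l:subfield}
If a closed subfield~$F$ of~$X$ is not contained in~$X^p$, then~$X/F$ is finite and separable.
\end{lemma}

\begin{proof}
Take~$u$ in~$F \setminus X^p$, with~$\ord u \ge 0$ after inverting it if necessary.
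Then~$s \coloneqq u^{|\K|} - u$ is nonzero and of positive order, so~$X$ is finite over~$\F_p((s)) \subset F$.
Since~$[X : X^p] = p$ we have~$X = F X^p$, so~$X/F$ is separable.
\end{proof}

\section{Closed subgroups in odd characteristic}
\label{s:odd}
Throughout this section~$p$ is odd and~$H$ is a closed subgroup of~$\cN$.
In~\S\ref{s:subspaces} we obtain lines and projective connections from invariant spaces of vector fields.
The ``only if'' part of Theorem~\ref{t:criterion} is shown in~\S\ref{s:proof criterion}.
We denote by~$\Wr$ the Wronskian.
It is $X^p$-multilinear, and it is nonzero precisely when its arguments are linearly independent over~$X^p$.

\subsection{Invariant spaces of vector fields}
\label{s:subspaces}
A subset~$U$ of~$X$ is \emph{invariant} if~$h^* U = U$ for every~$h$ in~$H$.

\begin{prop}
\label{p:subspace}
If there is an invariant $X^p$-subspace of~$X$ different from~$0$ and~$X$, then~$H$ preserves a line or a projective connection.
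\end{prop}

The three-dimensional case relies on the next lemma.

\begin{lemma}
\label{l:operator}
Suppose that an invariant set~$U$ is annihilated by exactly one operator of the form
\[ Pw = w^{[3]} + b_1 w^{[2]} + b_2 w' + b_3 w, \quad \text{with } b_1, b_2, b_3 \in X. \]
Then~$H$ preserves a line or a projective connection.
\end{lemma}

\begin{proof}
For~$u = h^* w$ we have
\[ (h')^2 \, w^{[3]}(h) = u^{[3]} + 2 S(h) u' + S(h)' u. \]
Multiplied by~$6$, this is the classical transformation rule in characteristic zero: both sides are operators in~$u$ with the same leading term that annihilate~$1/h'$, $h/h'$ and~$h^2/h'$.
As the identity has integer coefficients, it holds in every characteristic.
Moreover, $w'(h) - u'$ is a multiple of~$u$, and~$h' w^{[2]}(h) - u^{[2]}$ is a linear combination of~$u$ and~$u'$, with coefficients depending only on~$h$.
Hence~$(h')^2 (Pw)(h) = \widetilde{P} u$ for an operator~$\widetilde{P}$ of the same form as~$P$.
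For~$h$ in~$H$ it annihilates~$U$, so~$\widetilde{P} = P$.

Comparing the coefficients of~$u^{[2]}$ gives~$b_1(h) h' = b_1$.
If~$b_1 \neq 0$, then~$H$ fixes the vector field~$1/b_1$.
If~$b_1 = 0$, then the coefficients of~$u'$ give $b_2(h) (h')^2 + 2 S(h) = b_2$, so~$H$ preserves the projective connection~$b_2/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:subspace}]
Let~$u_1, \ldots, u_r$ be a basis of the subspace, so~$1 \le r \le p - 1$, and let~$W$ be its Wronskian.
If~$r = 3$, then~$p \ge 5$ and the operators in Lemma~\ref{l:operator} are $X^p$-linear.
Since~$W \neq 0$, exactly one of them annihilates the subspace, and the lemma applies.

If~$r \neq 3$, then~$j \coloneqq r(r - 3)/2$ is not divisible by~$p$.
For~$h$ in~$H$ we have
\[ (h')^j W(h) = \Wr(h^* u_1, \ldots, h^* u_r) \in X^p W. \]
So, if~$j \ell \equiv - 1 \pmod{p}$, then~$H$ preserves the line~$X^p W^{\ell}$.
\end{proof}

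\subsection{The field of multipliers}
\label{s:proof criterion}
We need two more lemmas.
The first is the identity mentioned in~\S\ref{s:intro criterion}.
Write~$\ad(u) w \coloneqq [u, w]$.

\begin{lemma}
\label{l:razmyslov}
For all~$u_1$, $u_2$, $u_3$ and~$w$ in~$X$, summing over the permutations~$\tau$ of~$\{1, 2, 3\}$ we have
\[ \sum_{\tau} \sgn(\tau) \ad(u_{\tau(1)}) \ad(u_{\tau(2)}) \ad(u_{\tau(3)}) w = - 2 \Wr(u_1, u_2, u_3) \, w. \]
\end{lemma}

\begin{proof}
The left side is a multilinear differential polynomial over~$\Z$, alternating in the~$u_i$, each of whose monomials involves three derivatives in total.
In each monomial the~$u_i$ must be differentiated distinct numbers of times, so these numbers are~$0$, $1$ and~$2$.
The left side is thus an integer multiple of~$\Wr(u_1, u_2, u_3) w$.
At~$(u_1, u_2, u_3, w) = (1, t, t^2, 1)$ it equals~$-4$, and the Wronskian equals~$2$.
\end{proof}

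Call an integer~$i \ge 1$ \emph{full} if for every~$a$ in~$\K$ the group~$H$ has an element of the form~$t + a t^{i + 1} + O(t^{i + 2})$.

\begin{lemma}
\label{l:four}
If four consecutive integers are full, then~$H$ is open.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:taylor}, if~$i$ and~$j$ are full and~$i \not\equiv j \pmod{p}$, then~$i + j$ is full.
Suppose all the integers in~$[a, b]$ and in~$[a', b']$ are full, with~$a < b$ and~$a' < b'$.
Each integer in~$[a + a' + 1, b + b' - 1]$ can be written both as~$i + j$ and as~$(i + 1) + (j - 1)$, with summands in these intervals.
Since~$p$ is odd, one of the two pairs is incongruent modulo~$p$, so this integer is full.
Starting from~$[a, a + 3]$, by induction all the integers in $[m(a + 1) - 1, m(a + 2) + 1]$ are full, for every~$m \ge 1$.
So every large integer is full.
As~$H$ is closed, it contains every series sufficiently close to~$\id$.
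\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{t:criterion}]
Suppose~$H$ preserves no subfield, line, or projective connection.
We show that~$H$ is open.
A nontrivial finite group preserves its fixed field, so~$H$ is infinite.
Let~$(\fh_d)$ be given by Proposition~\ref{p:limit}.
The $X^p$-span of~$\fh_1$ is invariant and nonzero, so by Proposition~\ref{p:subspace} there is a basis~$u_1, \ldots, u_p$ of~$X$ over~$X^p$ contained in~$\fh_1$.

For~$d \ge 1$ consider the additive group
\[ M_d \coloneqq \{ m \in X : m \fh_e \subset \fh_{d + e} \text{ for every~$e \ge 1$} \}. \]
We have~$M_d M_e \subset M_{d + e}$.
By Lemma~\ref{l:razmyslov}, $M_3$ contains the Wronskian of any three elements of~$\fh_1$, so it is nonzero.
The quotients of two elements of the same~$M_d$, with~$d$ arbitrary, therefore form a field.
Let~$F$ be its closure.
By Proposition~\ref{p:limit}(3), for~$h$ in~$H$ the map~$m \mapsto \chi(h)^d m(h)$ preserves~$M_d$.
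Hence~$F \circ h = F$.

\partn{Step 1, $F$ contains~$X^p$}
If~$F \not\subset X^p$, then~$F = X$ by Lemma~\ref{l:subfield} and our hypothesis.
Suppose~$F \subset X^p$.
Then the Wronskians of triples in~$\fh_1$ lie in a single $X^p$-line, and by multilinearity so do those of all triples in~$X$.
Since $\Wr(1, t, t^2) = 2$ and $\Wr(1, t, t^3) = 6t$, this forces~$p = 3$.

If~$F \subset X^9$, then by Cramer's rule the coordinates of each element of~$\fh_1$ in the basis~$u_1, u_2, u_3$ are in~$X^9$.
So the $X^9$-span~$U$ of this basis equals that of~$\fh_1$, and it is invariant because~$\chi$ takes values in~$X^9$.
The operators in Lemma~\ref{l:operator} are $X^9$-linear, and~$\Wr(u_1, u_2, u_3) \neq 0$, so exactly one of them annihilates~$U$.
That lemma contradicts our hypothesis.
Thus~$F \not\subset X^9$.
Lemma~\ref{l:subfield} and our hypothesis, applied to the field of cube roots of the elements of~$F$, give~$F = X^3$.

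\partn{Step 2, $H$ is open}
Write each monomial~$a t^j$, with~$a$ in~$\K^*$ and~$0 \le j \le 3$, in the basis~$u_1, \ldots, u_p$.
By Step~1 the coordinates can be approximated by quotients as above, and we can bring these finitely many quotients to a common denominator~$m \neq 0$ in some~$M_d$.
Then for all~$a$ and~$j$ the group~$\fh_{d + 1}$ has an element of the form~$m (a t^j + O(t^4))$.
For large~$n$, it follows that the four integers $(d + 1) a_n + \ord m - 1 + j$ are full.
We conclude by Lemma~\ref{l:four}.
\end{proof}

\section{Closed subgroups in characteristic two}
\label{s:two}
In this section~$p = 2$.
The right side of the identity in Lemma~\ref{l:razmyslov} now vanishes, and we work with square roots of vector fields and of differential forms instead.
Recall that an element of~$X$ is a square if and only if its derivative vanishes.

For~$h$ in~$\cN$ define power series~$w_h$, $c_h$, $\gamma_h$, $b_h$ and~$\sigma_h$ by
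\[ h' = c_h^2, \quad c_h = 1 + \gamma_h, \quad w_h = h - t = b_h^2 + t \gamma_h^2, \quad \sigma_h^2 = \frac{c_h'}{c_h} + \frac{h^{[2]}}{h'}. \]
The last expression is a square because $(h^{[2]})' = h^{[3]} = (c_h')^2$.
This also gives~$\sigma_h^4 = S(h)$.
Let~$E_+$ and~$E_-$ be copies of~$X$, on which~$h$ acts by $h^\bullet u \coloneqq u(h) c_h$ and by $h^\bullet u \coloneqq u(h) / c_h$, respectively.
Put~$Q \coloneqq E_- \oplus E_+$; the order of an element of~$Q$ is the least order of its components.
By the chain rule and~\eqref{e:schwarz},
\begin{equation}
\label{e:cocycles}
c_{g \circ h} = c_g(h) c_h
\quad \text{and} \quad
\sigma_{g \circ h} = h^\bullet \sigma_g + \sigma_h \text{ in } E_+.
\end{equation}

\begin{prop}
\label{p:two}
A closed subgroup~$H$ of~$\cN$ that is not open has one of the following properties.
\begin{enumerate}
\item[(a)] It preserves a subfield, as in Theorem~\ref{t:criterion}.
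\item[(b)] There is~$v \neq 0$ in~$X$ such that~$h^* v = v$ for every~$h$ in~$H$.
\item[(c)] There is~$\rho$ in~$E_+$ such that~$h^\bullet \rho + \sigma_h = \rho$ for every~$h$ in~$H$.
\item[(d)] It preserves an $X^2$-subspace of~$Q$ different from~$0$, $E_-$, $E_+$ and~$Q$.
\end{enumerate}
\end{prop}

The proof is in~\S\ref{s:proof two}, after the estimates of~\S\ref{s:level}.

\subsection{The level filtration}
\label{s:level}
Define the \emph{level} of~$x$ in~$\cN$ by $\mu(x) \coloneqq \min \{ \ord w_x, \ord \gamma_x \}$.
The series of level at least~$n$ form an open normal subgroup~$\cN(n)$, by~\eqref{e:cocycles}.
Put $\Psi(x) \coloneqq (b_x, \sigma_x) \in Q$, and define an $X^2$-bilinear map~$\omega \colon Q \times Q \to X$ by
\[ \omega((b_1, \sigma_1), (b_2, \sigma_2)) \coloneqq b_1 \sigma_2 + b_2 \sigma_1 + (b_1 b_2)'. \]
It satisfies $\omega(h^\bullet u_1, h^\bullet u_2) = \omega(u_1, u_2)(h)$, and it is nonzero on~$E_- \times E_-$.

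\begin{lemma}
\label{l:level}
Let~$n \ge 2$, let~$x$ and~$y$ be in~$\cN(n)$ with commutator~$z$, and let~$h$ be in~$\cN$.
\begin{enumerate}
\item We have $\gamma_x' = (\sigma_x + b_x')^2 + O(t^{2n - 1})$ and $\ord \Psi(x) \ge n/2 - 1$.
\item Modulo~$t^n$, we have $\Psi(x \circ y) \equiv \Psi(x) + \Psi(y)$ and $\Psi(h^{-1} \circ x \circ h) \equiv h^\bullet \Psi(x)$.
\item Modulo~$t^{3n - 2}$, we have $w_z \equiv 0$ and
\[ \gamma_z \equiv w_x \gamma_y' + w_y \gamma_x' \equiv \omega(\Psi(x), \Psi(y))^2. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(1) follows from $x^{[2]} = (b_x')^2 + t (\gamma_x')^2$ and the definition of~$\sigma_x$.
For the first component, part~(2) follows from Lemma~\ref{l:taylor} and $w_x = b_x^2 + O(t^{2n + 1})$.
For the second, note that~$y^\bullet u \equiv u \bmod t^n$ for every power series~$u$, and that by~\eqref{e:cocycles} the conjugate $\widetilde{x} \coloneqq h^{-1} \circ x \circ h$ satisfies
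\begin{equation}
\label{e:conjugate}
c_{\widetilde{x}} = c_x(h) \frac{c_h}{c_h(\widetilde{x})}
\quad \text{and} \quad
\sigma_{\widetilde{x}} = h^\bullet \sigma_x + (\widetilde{x}^\bullet - 1) \sigma_h.
\end{equation}
In part~(3), the assertion on~$w_z$ follows from Lemma~\ref{l:taylor}, because~$w_x' = \gamma_x^2$ and~$w_y' = \gamma_y^2$.
The one on~$\gamma_z$ follows from part~(1) and from Taylor's formula applied to
\[ c_z(y \circ x) = \frac{c_x(y)}{c_x} \cdot \frac{c_y}{c_y(x)}. \qedhere \]
\end{proof}

Suppose that~$h$ in~$\cN$ satisfies
\begin{equation}
\label{e:gap}
r \coloneqq \ord \gamma_h < + \infty \quad \text{and} \quad \ord w_h \ge r + 2.
\end{equation}
Then on both~$E_-$ and~$E_+$ the difference operator~$h^\bullet - 1$ multiplies leading terms by the leading term of~$\gamma_h$.
The next lemma follows the iterates of this operator inside the group.

\begin{lemma}
\label{l:iterate}
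Let~$h$ satisfy~\eqref{e:gap}, let~$x_0$ have level at least~$10r + 2$, and define recursively $x_{j + 1} \coloneqq h^{-1} \circ x_j \circ h \circ x_j^{-1}$.
Then for every~$j \ge 0$,
\[ \mu(x_j) \ge \mu(x_0) + 2rj - 4r - 1. \]
If~$\Psi(x_0)$ has order at most~$\mu(x_0) - 10r - 2$, then~$\Psi(x_j)$ has the same leading term as~$\gamma_h^j \Psi(x_0)$.
The same holds for each component of~$\Psi$ separately.
\end{lemma}

\begin{proof}
Put
\[ \nu(x) \coloneqq \min \{ \ord w_x - 4r - 1, \ \ord \gamma_x' - 2r, \ \ord \gamma_x \}, \]
so that $\mu - 4r - 1 \le \nu \le \mu$.
For the first assertion it suffices to show that $n \coloneqq \nu(x_0) \ge 6r + 1$ implies $\nu(x_1) \ge n + 2r$.
We drop the subscript~$x_0$, and put $\widetilde{x} \coloneqq h^{-1} \circ x_0 \circ h$.
For every~$u$ in~$X$ we have $u(h) - u = u' w_h + O(t^{\ord u + 2r + 2})$, and~$h' - 1$ has order~$2r$.
Since~$w' = \gamma^2$,
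\[ w_{x_1}(x_0) = \frac{w(h)}{h'} - w + O(t^{2 \ord w}) = O(t^{n + 6r + 1}). \]
By~\eqref{e:conjugate},
\[ c_{x_1}(x_0) = \frac{c(h)}{c} \cdot \frac{c_h}{c_h(\widetilde{x})}. \]
The first factor is~$1 + O(t^{n + 2r})$ and the second is~$1 + O(t^{n + 4r + 1})$, so $\ord \gamma_{x_1} \ge n + 2r$.
The series~$\theta \coloneqq c'/c$ has order at least~$n + 2r$ and satisfies~$\theta' = \theta^2$.
So the logarithmic derivative~$\theta(h) h' - \theta$ of the first factor is~$O(t^{n + 4r})$, as is that of the second.
Hence $\ord \gamma_{x_1}' \ge n + 4r$, and~$\nu(x_1) \ge n + 2r$.

By Lemma~\ref{l:level}(2) we have $\Psi(x_{j + 1}) \equiv (h^\bullet - 1) \Psi(x_j) \bmod t^{\mu(x_j)}$.
If $m \le \mu(x_0) - 10r - 2$, then $m + r(j + 1) < \mu(x_j)$.
The remaining assertions follow by induction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:two}}
\label{s:proof two}
Suppose~$H$ has none of the properties (a)--(d), so in particular it is infinite.
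We show that~$H$ is open.

Given a sequence of even integers~$(a_n)$ tending to~$+\infty$ and convergent in~$\Z_2$, let~$\fq$ be the set of limits of~$t^{- a_n} \Psi(x_n)$, over the sequences~$(x_n)$ in~$H$ for which $\mu(x_n) - 2a_n$ is bounded from below.
By Lemma~\ref{l:level}(2), $\fq$ is stable under~$\chi(h) h^\bullet$ for every~$h$ in~$H$, with~$\chi$ as in~\eqref{e:chi}.
As~(d) fails,
\begin{equation}
\label{e:span}
\text{the $X^2$-span of~$\fq$ is~$0$, $E_-$, $E_+$ or~$Q$.}
\end{equation}
In Steps~1 to~3, the variable~$x$ ranges over~$H \setminus \{ \id \}$.

\partn{Step 1, $\ord w_x - \ord \gamma_x$ is unbounded from above}
Suppose not, and let~$x_n \to \id$.
Then $\mu(x_n) = 2 \ord b_{x_n} + O(1)$.
Take~$a_n$ even and within distance~$1$ of~$\ord b_{x_n}$.
Passing to a subsequence, and using Lemma~\ref{l:level}(1), we obtain an element of~$\fq$ with nonzero first component.
By~\eqref{e:span}, $\omega$ does not vanish on~$\fq \times \fq$.
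Lemma~\ref{l:level}(3) then gives commutators~$z_n$ with $\ord \gamma_{z_n} = 4 a_n + O(1)$ and $\ord w_{z_n} \ge 6 a_n - O(1)$, a contradiction.

\partn{Step 2, $\mu(x) - \ord \sigma_x$ is unbounded from above}
Suppose not.
By Step~1 there are~$x_n$ with $\ord w_{x_n} - \ord \gamma_{x_n} \to + \infty$.
For large~$n$ we have $\mu(x_n) = \ord \gamma_{x_n}$, and this tends to~$+ \infty$.
Passing to a subsequence, $\sigma_{x_n} / \gamma_{x_n}$ has a limit~$\rho$.
Given~$h$ in~$H$, put $y_n \coloneqq h^{-1} \circ x_n \circ h$ and let~$z_n$ be the commutator of~$x_n$ and~$y_n$.
For~$y$ in~$\cN$ and~$u$ in~$E_+$ we have
\[ (y^\bullet - 1) u = \gamma_y u + O(t^{\ord u + \ord w_y - 1}). \]
So by~\eqref{e:conjugate}, $\gamma_{y_n} / \gamma_{x_n}(h) \to 1$ and $\sigma_{y_n} / \gamma_{y_n} \to h^\bullet \rho + \sigma_h$.
By~\eqref{e:cocycles},
\[ \frac{(y_n \circ x_n)^\bullet \sigma_{z_n}}{\gamma_{x_n} \gamma_{y_n}}
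= \frac{(y_n^\bullet - 1) \sigma_{x_n} + (x_n^\bullet - 1) \sigma_{y_n}}{\gamma_{x_n} \gamma_{y_n}}
\longrightarrow \rho + h^\bullet \rho + \sigma_h. \]
On the other hand, $\mu(z_n) - 2 \mu(x_n) \to + \infty$ by Lemma~\ref{l:level}(3).
Our assumption, applied to~$z_n$, forces the limit above to be zero.
Thus~(c) holds, a contradiction.

\partn{Step 3, $\mu(x) - \ord b_x$ is unbounded from above}
Let~$(\fh_d)$ be as in Proposition~\ref{p:limit}.
If some~$\fh_d$ has a nonzero element with zero derivative, then along a sequence~$(x_n)$ defining it we have $\ord b_{x_n} = \frac{1}{2} \ord w_{x_n}$ for large~$n$, and $\ord \gamma_{x_n} - \ord b_{x_n} \to + \infty$.
This gives the claim.
Otherwise, since~$[u, w] = (uw)'$ has zero derivative, all brackets of elements of~$\fh_1$ vanish.
Then the quotient of two nonzero elements of~$\fh_1$ is a square, so~$v \coloneqq u/u'$ does not depend on~$u$ in~$\fh_1 \setminus \{ 0 \}$.
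As~$(h^* u)' = u'(h)$, this~$v$ satisfies~(b), a contradiction.

\partn{Step 4, leading terms of~$\Psi$}
By Step~1 we can fix~$h$ in~$H$ satisfying~\eqref{e:gap}.
Apply Lemma~\ref{l:iterate} to an element given by Step~2, and to one given by Step~3.
Taking for~$(a_n)$ a suitable subsequence of~$(rj)_{j \text{ even}}$, we obtain a set~$\fq$ with nonzero projections to both~$E_-$ and~$E_+$.
By~\eqref{e:span}, it contains a basis~$u_1, \ldots, u_4$ of~$Q$ over~$X^2$.
Let~$(x_{i, n})_n$ be a sequence defining~$u_i$.

Let~$M_d$ be the additive group generated by the products of~$d$ values of~$\omega$ on~$\fq \times \fq$.
As in~\S\ref{s:proof criterion}, the closure~$F$ of the field of quotients of two elements of the same~$M_d$ is preserved by~$H$.
Since~$M_1$ spans~$X$ over~$X^2$, we have~$F \not\subset X^2$.
As~(a) fails, $F = X$ by Lemma~\ref{l:subfield}.

If~$z_n$ is the commutator of the $n$-th terms of sequences defining~$u$ and~$\widehat{u}$ in~$\fq$, then by Lemma~\ref{l:level}(3) the operator $t^{- 4 a_n}(z_n^\bullet - 1)$ converges in norm, on~$Q$, to multiplication by~$\omega(u, \widehat{u})^2$.
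Taking sums and products, for each~$m$ in~$M_d$ there are elements~$P_n(m)$ of the group ring~$\F_2[H]$ such that $t^{- 4 d a_n} P_n(m)$ converges in norm to multiplication by~$m^2$.

Write each~$e t^j$, with~$e$ in~$\K \oplus \K$ and~$0 \le j < r$, as~$\sum \lambda_i^2 u_i$.
Approximate the~$\lambda_i$ by quotients~$m_i/m$ of elements of~$M_d$, with~$d$ and~$m \neq 0$ independent of~$e$ and~$j$, so that $\sum m_i^2 u_i = m^2 (e t^j + O(t^r))$.
Fix a large~$n$.
Then for every large~$n'$,
\[ \sum_i P_n(m_i) \Psi(x_{i, n'}) = t^{4 d a_n + a_{n'}} m^2 \left( e t^j + O(t^r) \right). \]
By Lemma~\ref{l:level}(2), modulo~$t^{2 a_{n'} - O(1)}$ the left side is the value of~$\Psi$ at an element of~$H$ of level at least~$2 a_{n'} - O(1)$.
Fixing a large~$n'$, we obtain elements of~$H$ that realize all leading terms of~$\Psi$ in~$r$ consecutive orders, and to which Lemma~\ref{l:iterate} applies.
That lemma gives a constant~$C$ such that, for every large~$\ell$, each leading term of order~$\ell$ is realized in~$H \cap \cN(2\ell - C)$.
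By Lemma~\ref{l:level}(2) and successive approximation, for large~$\ell$ we get
\begin{equation}
\label{e:onto}
\{ u \in Q : \ord u \ge \ell \} \subset \Psi(H \cap \cN(2\ell - C)) + \{ u \in Q : \ord u \ge 2\ell - C \}.
\end{equation}

\partn{Step 5, $H$ is open}
Let~$a$ be in~$\K$, let~$j$ be large, and put~$\ell \coloneqq \lfloor j/2 \rfloor$.
Apply~\eqref{e:onto} to~$(a t^\ell, 0)$ and~$(0, t^{j - \ell})$.
By Lemma~\ref{l:level}(3), the commutator~$z \in H$ of the resulting elements satisfies
\begin{equation}
\label{e:central}
w_z \equiv 0 \quad \text{and} \quad \gamma_z \equiv a^2 t^{2j} \mod t^{3j - O(1)}.
\end{equation}
Now let~$y$ in~$\cN$ have large level~$n$.
By Lemma~\ref{l:level} and~\eqref{e:onto}, the coset~$Hy$ has an element~$y_1$ of level at least~$n - O(1)$ with $\ord \Psi(y_1) \ge n - O(1)$.
Then~$w_{y_1}$ and~$\gamma_{y_1}'$ have order at least~$2n - O(1)$.
So, modulo~$t^{n + 1}$, the series~$\gamma_{y_1}$ is a sum of monomials~$a^2 t^{2j}$ with~$2j \ge n - O(1)$.
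Composing with elements as in~\eqref{e:central} removes them, and yields an element of~$Hy$ of level greater than~$n$.
Repeating this and using that~$H$ is closed, we conclude that~$y$ is in~$H$.
Thus~$H$ is open, and Proposition~\ref{p:two} is proved.
\qed

\section{Counting invariant structures}
\label{s:counting}
In~\S\ref{s:difference} we bound the kernel of the difference operator in terms of the lower ramification numbers.
We use this in~\S\ref{s:common} to count the series that share a structure with a given one.
The proofs of the theorems are completed in~\S\ref{s:proofs}.
Put~$\cO \coloneqq \K[[t]]$.

\subsection{The difference operator}
\label{s:difference}
Fix~$f \neq \id$ in~$\cN$ and an integer~$r \ge 0$ with $i_r(f) < + \infty$, and put~$\varepsilon \coloneqq p^{- r - 1}$.
If~$f$ has finite order we can take~$1/\varepsilon$ equal to this order, and otherwise we can take~$\varepsilon$ arbitrarily small.
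We use Sen's theorem~\cite[Theorem~1]{Sen69}: if~$n \ge 1$ and $i_n(f) < + \infty$, then $i_n(f) \equiv i_{n - 1}(f) \pmod{p^n}$.
The first half of the next proof is also an argument of Sen.

\begin{lemma}
\label{l:sen}
Let~$j$ be an integer and put $\Delta u \coloneqq u(f) (f')^j - u$.
Then the orders of all the~$u \neq 0$ satisfying $\ord \Delta u > \ord u + i_r(f)$ are congruent modulo~$p^{r + 1}$.
In particular, for~$a < b$ the kernel of~$\Delta$ on~$t^a \cO / t^b \cO$ has dimension at most $\varepsilon (b - a) + i_r(f) + 1$.
\end{lemma}

\begin{proof}
For~$m \ge 1$ let~$e_m$ be the product of the series $t, f, \ldots, f^{m - 1}$, and let~$v(m)$ be the $p$-adic valuation of~$m$.
Then~$e_m$ has order~$m$, and $e_m(f) - e_m = e_m (f^m - t)/t$ has order~$m + i_{v(m)}(f)$.
By Sen's theorem, those of these numbers that are finite are pairwise distinct.
Expanding a series~$x$ of order~$m \ge 1$ in terms of $e_m, e_{m + 1}, \ldots$, we get
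\[ \ord(x(f)/x - 1) \le i_{v(m)}(f). \]
If~$u_1$ and~$u_2$ are as in the lemma and $\ord u_1 > \ord u_2$, then for~$x = u_1/u_2$ the left side exceeds~$i_r(f)$.
Hence~$v(m) > r$.
For the last assertion, note that the orders of the elements of the kernel that are less than~$b - i_r(f)$ lie in a single class modulo~$p^{r + 1}$.
\end{proof}

\subsection{Series sharing a structure}
\label{s:common}
We keep the notation of~\S\ref{s:difference}.

\begin{prop}
\label{p:count}
Consider one of the three types of structure in Theorem~\ref{t:criterion}, with~$p$ odd for types~(b) and~(c).
Put~$\kappa \coloneqq 1/2$ for subfields and~$\kappa \coloneqq 2/p$ for lines.
For projective connections, put~$\kappa \coloneqq 3/p$ if~$p \ge 5$ and~$\kappa \coloneqq 1/3$ if~$p = 3$.
\begin{enumerate}
\item The stabilizer of each structure of this type has Hausdorff dimension at most~$\kappa$.
\item The union of the stabilizers of the structures of this type that are preserved by~$f$ has Hausdorff dimension at most~$\kappa + \varepsilon$.
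For lines, if~$p = 3$ and~$f$ has order~$3$, then it has dimension at most~$8/9$.
\end{enumerate}
\end{prop}

\begin{proof}
We use repeatedly the following observation about a bounded subset~$E$ of~$X$.
If for each~$m < n$ the coefficient of~$t^m$ takes at most~$\beta_m$ values on those differences of elements of~$E$ that have order at least~$m$, then~$E$ meets at most~$\prod_{m < n} \beta_m$ classes modulo~$t^n$.

We split the structures into countably many families, and prove two estimates in each family.
\begin{enumerate}
\item[(i)] The series preserving some structure in a given class modulo~$t^n$ meet at most~$|\K|^{\kappa n + O(1)}$ classes modulo~$t^n$.
\item[(ii)] The structures preserved by~$f$ fall into at most~$|\K|^{\varepsilon n + O(\log n)}$ classes modulo~$t^n$.
\end{enumerate}
The first gives~(1), and together they give the bound~$\kappa + \varepsilon$ in~(2).

\partn{Case 1, projective connections}
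A family consists of those~$\rho$ whose order is at least a given integer.
By~\eqref{e:schwarz}, the formula $\rho \cdot h \coloneqq \rho(h) (h')^2 + S(h)$ defines an action by isometries.
If~$g_1$ and~$g_2$ preserve connections congruent to~$\rho$ modulo~$t^n$, then $h \coloneqq g_1 \circ g_2^{-1}$ satisfies $\rho \cdot h \equiv \rho \bmod t^n$.
Let~$a t^m$ be the leading term of~$w \coloneqq h - t$, so that $m = \ord(g_1 - g_2)$, and write $\rho = \sum \rho_j t^j$.
The part of~$\rho \cdot h - \rho$ that is linear in~$w$ is $w^{[3]} + 2 \rho w' + \rho' w$.
If $j \coloneqq \ord \rho < - 2$, then the coefficient of~$t^{m + j - 1}$ in~$\rho \cdot h - \rho$ is $a \rho_j (2m + j)$.
Otherwise, the coefficient of~$t^{m - 3}$ is
\[ a \left( \binom{m}{3} + 2 \rho_{-2} (m - 1) \right). \]
For~$m < n$ the relevant coefficient must vanish.
This confines~$m$ to three classes modulo~$p$ if~$p \ge 5$.
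If~$p = 3$, it confines~$m$ to three classes modulo~$9$, because $\binom{m}{3} \equiv \lfloor m/3 \rfloor \pmod{3}$.
This proves~(i).
The difference~$u$ of two connections preserved by~$f$ satisfies $u(f) (f')^2 = u$, so~(ii) follows from Lemma~\ref{l:sen}.

\partn{Case 2, lines}
We represent~$X^p v$ by~$\rho \coloneqq v'/v$, which has order at least~$-1$.
The line is preserved by~$h$ if and only if $\rho(h) h' - h''/h' = \rho$.
We argue as in Case~1.
The relevant coefficient is now that of~$t^{m - 2}$, and it equals $a (m - 1)(\rho_{-1} - m)$.
This gives~(i), and~(ii) follows from Lemma~\ref{l:sen} with~$j = 1$.

Suppose~$p = 3$ and~$f$ has order~$3$, and let~$\K((s))$ be the fixed field of~$f$, so~$\ord s = 3$.
If~$u$ is the difference of the representatives of two lines preserved by~$f$, then the form~$u \, dt$ is logarithmic and invariant by~$f$.
So it equals $\sum \tau_j s^j \, ds/s$ with~$\tau_j$ in~$\K$, and it is fixed by the Cartier operator; that is, $\tau_{3j} = \tau_j^3$ for every~$j$.
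The least~$j$ with~$\tau_j \neq 0$ is therefore zero or prime to~$3$.
Since $\ord u = 3j - 3 + \ord s'$, apart from one value~$\ord u$ lies in two classes modulo~$9$.
Thus~(ii) holds with~$\varepsilon$ replaced by~$2/9$, and $2/3 + 2/9 = 8/9$.

\partn{Case 3, subfields}
Write~$Y = k((s))$ with~$k \coloneqq Y \cap \K$, and~$\cO_Y \coloneqq k[[s]]$.
Separability gives~$s' \neq 0$.
A family is obtained by fixing~$k$, $e \coloneqq \ord s$, and~$\delta \coloneqq \ord s'$.
Note that $e [\K : k] = [X : Y] \ge 2$.
By the class of~$Y$ modulo~$t^n$ we mean the ring~$\cO_Y + t^n \cO$.

If~$g_1$ and~$g_2$ preserve subfields in the class of~$Y$, then $s(g_1) - s(g_2)$ is in~$\cO_Y + t^n \cO$.
When $\delta < \ord(g_1 - g_2) < n - \delta$, its leading term is that of~$s' \cdot (g_1 - g_2)$, and it must be the leading term of an element of~$Y$.
This gives at most~$|k|^{n/e + O(1)}$ classes, and proves~(i).

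To prove~(ii), let~$n > 2e$, and let~$Y$ and~$Y_1$ be subfields of the family that are preserved by~$f$ and have the same class modulo~$t^n$.
Then~$Y_1$ has a uniformizer $s_1 = s + y$ with~$\ord y \ge n$.
Consider the finite group
\[ V \coloneqq t^n \cO \big/ \left( t^{2n - e} \cO + (\cO_Y \cap t^n \cO) \right). \]
If~$\psi(s)$ is in~$\cO_Y \cap t^n \cO$, then $\psi(s) \equiv \psi(s_1) \bmod t^{2n - e}$.
So the image of~$y$ in~$V$ determines the class of~$Y_1$ modulo~$t^{2n - e}$.

Write $s(f) = \varphi(s)$ and $s_1(f) = \varphi_1(s_1)$, with~$\varphi$ and~$\varphi_1$ power series over~$k$.
Then $\varphi_1(s) \equiv \varphi(s) \bmod t^n$, and hence
\[ y(f) = \varphi_1(s + y) - \varphi(s) \equiv \varphi_1(s) - \varphi(s) + \varphi'(s) y \mod t^{2n - e}. \]
Since~$\varphi'(s)$ is a unit of~$\cO_Y$, the image of~$y$ is in the kernel of the endomorphism of~$V$ induced by $Dy \coloneqq y(f)/\varphi'(s) - y$.
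An endomorphism of a finite abelian group has kernel and cokernel of the same size, and the cokernel does not grow on passing to a quotient.
So this kernel is no larger than that of~$D$ on~$t^n \cO / t^{2n - e} \cO$.
By the chain rule $D(s' u) = s' (f^* u - u)$.
Lemma~\ref{l:sen} with~$j = - 1$ then shows that each class modulo~$t^n$ of subfields preserved by~$f$ splits into at most~$|\K|^{\varepsilon (n - e) + O(1)}$ such classes modulo~$t^{2n - e}$.
Estimate~(ii) follows by induction.
\end{proof}

\subsection{Proofs of the theorems}
\label{s:proofs}

\begin{proof}[Proofs of Theorems~\ref{t:criterion} and~\ref{t:dimension}]
Open subgroups have dimension~$1$, so Proposition~\ref{p:count}(1) gives the ``if'' part of Theorem~\ref{t:criterion}.
The converse was shown in~\S\ref{s:odd}.
It implies that the exceptional set in Theorem~\ref{t:dimension} is the union of the three sets in Proposition~\ref{p:count}(2).
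Its dimension is therefore at most~$\delta_p + \varepsilon$.
If~$f$ has infinite order, we let~$\varepsilon \to 0$.
If~$f$ has finite order~$1/\varepsilon$, then $\delta_p + \varepsilon \le 4/5$ unless~$p = 3$ and~$\varepsilon = 1/3$.
In that case the three bounds are~$5/6$, $8/9$ and~$2/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:random}]
The pairs generating an open subgroup form a Borel set.
For odd~$p$, the theorem thus follows from Theorem~\ref{t:dimension} and Fubini's theorem.

Suppose~$p = 2$ and that~$f$ has infinite order.
The series that share a subfield with~$f$ form a null set by Proposition~\ref{p:count}.
Closed subgroups that are not open are null.
So for the first assertion it suffices to show that~$f$ preserves finitely many objects as in (b), (c) and~(d) of Proposition~\ref{p:two}, and that none of these objects has open stabilizer.

The fixed field of~$f$ is~$\K$, for otherwise~$X$ would be finite over it.
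Hence, for a semilinear action of~$f$ on a finite-dimensional vector space over~$X$ or~$X^2$, fixed vectors that are independent over~$\K$ are independent over the larger field.
So there are finitely many fixed vectors.
This gives finiteness in~(b), and in~(c) by taking differences.
In~(d), passing to exterior powers reduces us to invariant subspaces of dimension one.
By the Jordan--H\"older theorem these fall into finitely many isomorphism classes.
Those in the class of~$L$ are images of equivariant linear maps defined on~$L$, and such maps are fixed vectors of a space of homomorphisms.
So they are finite in number.

For~$m \ge 2$, the series~$t + t^m$ can fix a nonzero vector field or differential form only if~$m$ has the same parity as its order.
Thus the stabilizers of vector fields and of forms are not open.
For $y_m \coloneqq t + t^{4m + 3}$ we have $\gamma_{y_m} = t^{2m + 1}$ and $\ord \sigma_{y_m} = m$, and $t^{-2m}(y_m^\bullet - 1)$ converges on~$Q$ to multiplication by~$t$.
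So a given~$\rho$ in~$E_+$ does not satisfy $y_m^\bullet \rho + \sigma_{y_m} = \rho$ for large~$m$.
Moreover, an $X^2$-subspace of~$Q$ with open stabilizer is stable under multiplication by~$t$, so it is an $X$-subspace.
If it were as in~(d), it would be spanned by some~$(1, u)$ with~$u \neq 0$, and its stabilizer would fix the form~$u \, dt$.
This is impossible, and the first assertion follows.

For the second assertion, it remains to show that for each~$m \ge 2$ the elements of order~$m$ form a null set.
Let~$f$ have order~$m$, and put $T \coloneqq \sum_{j < m} (f^j)^*$.
This operator is nonzero by the linear independence of automorphisms, and it is linear over the fixed field of~$f$.
So for large~$n$ it induces a nonzero additive map $t^n \cO \to \cO / t^{2n - 1} \cO$.
For~$u$ in~$t^n \cO$, Lemma~\ref{l:taylor} shows that the $m$-th iterate of~$f \circ (t + u)$ is $t + Tu + O(t^{2n - 1})$.
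Hence at most half of the series congruent to~$f$ modulo~$t^n$ have order~$m$.
The set of elements of order~$m$ thus contains none of its density points, and it is null by the Lebesgue density theorem.
\end{proof}

\section{Examples and a question}
\label{s:examples}

\begin{example}
\label{ex:sharp}
We show that the bound~$\delta_p$ in Theorem~\ref{t:dimension} is attained, using subgroups of the kinds studied in~\cite{BK03,Ers04}.
Let~$p$ be odd.
The odd series in~$\cN$ preserve the subfield~$\K((t^2))$, and they form a set of dimension~$1/2$.
Let~$a$, $b$ and~$c$ range over~$\K[[t^p]]$, with~$a(0) = 1$ and~$b(0) = 0$.
The series~$at + b$ preserve the line~$X^p$, and they form a set of dimension~$2/p$.
For~$p \ge 5$, the series $h = (at + b)/(ct + 1)$ preserve the projective connection~$0$.
They form a set of dimension~$3/p$, because the identity $h''/h' = - 2c/(ct + 1)$ shows that~$h$ modulo~$t^{n + 2}$ determines~$(a, b, c)$ modulo~$t^n$.

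The polynomial $f \coloneqq t + t^{2p + 1}$ belongs to each of these sets.
Since~$p$ divides~$i_0(f)$, we have $i_n(f) = p^n i_0(f)$ for every~$n$, see~\cite{Sen69}, so~$f$ has infinite order.
Its exceptional set therefore has dimension exactly~$\delta_p$.
\end{example}

\begin{rem}
For~$p \ge 5$, lines can be omitted from Theorem~\ref{t:criterion}.
Indeed, a series that preserves~$X^p v$ also preserves the projective connection $\frac{1}{6}(u' - \frac{1}{2} u^2)$, where~$u \coloneqq - v'/v$.
For~$p = 3$ they cannot be omitted: the stabilizer of the line~$X^3$ has dimension~$2/3$, so by Proposition~\ref{p:count}(1) it preserves no subfield and no projective connection.
\end{rem}

For~$p = 2$ our arguments require the prescribed element to have infinite order.

\begin{question}
Suppose~$p = 2$, and let~$f \neq \id$ in~$\cN$ have finite order.
Is~$\langle f, g \rangle$ open for almost every~$g$?
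\end{question}

\end{document}
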